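# Beyond the exponent 2/m: sharp local Sobolev regularity for the porous medium equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of $\partial_tu=\Delta(|u|^{m-1}u)$ with $L^1$ data are known to lie in $L^p_tW^{s,p}_{x,\rm loc}$ for $p\le m$ and $s<2/m$. We improve the exponent $2/m$ for every $p<m$, in every dimension and without a sign condition. For $p$ near $m$, and for all $p<m$ when $m$ is near $1$, the exact range is $s<1/m+1/p$. We find the optimal exponent for all $p<m$ in one dimension, and for nonnegative solutions in every dimension.

## 1. Introduction

Let $m>1$ and $y^{[a]}=|y|^a\operatorname{sgn}y$. Let $u$ be the entropy (equivalently, mild) solution of
$$\partial_tu=\Delta u^{[m]}\ \text{ in }\mathbb R^d\times(0,\infty),\qquad u(0)=u_0\in L^1(\mathbb R^d).\tag{1.1}$$
We ask for which $(s,p)$ one has, for all $T,R>0$,
$$\|u\|_{L^p(0,T;W^{s,p}(B_R))}\le C\,(1+\|u_0\|_{L^1}),\qquad C=C(m,d,p,s,T,R).\tag{1.2}$$

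**Previous results.** Ebmeyer [E] and Tadmor–Tao [TT] obtained differentiability $s<2/(m+1)$ for bounded data. Gess [G] proved $u\in L^p_tW^{s,p}_{\rm loc}$ for $p<m$, $s<2/m$ and $u_0\in L^1\cap L^{1+\varepsilon}$. Gess, Sauer and Tadmor [GST] extended this to $L^1$ data and $p=m$, and added time regularity. Gess and Sauer [GSa] treated nonlocal analogues. Higher integrability of $\nabla u^{(m+1)/2}$ and $\nabla u^{[m]}$ was proved in [GiS, BDKS].

To my knowledge, $s<2/m$ is the best known range for general solutions. It is optimal for $p=m$. However, the optimality arguments in [G, GST] do not apply to local estimates with $p<m$.

**New results.**

**Theorem 1.** *For all $m>1$ and $d\ge1$ there is $p_0\in[1,m)$ such that (1.2) holds for all $u_0\in L^1$ whenever*
$$1\le p<m,\qquad 0<s<\frac1m+\frac1{\max(p,p_0)}.$$
*There is $m_0(d)>1$ such that one can take $p_0=1$ if $m\le m_0(d)$. If $d=1$, one can take $p_0=\max(1,p_*)$ with $p_*=\frac{m(m-1)}{m+1}$, so the range becomes $s<\min\{\frac1m+\frac1p,\frac2{m-1}\}$.*

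The upper bound for $s$ always exceeds $2/m$. For example, if $m=2$ then $\nabla u\in L^p((0,T)\times B_R)$ for all $p<2$.

**Theorem 2.** *If $u_0\ge0$, then (1.2) holds for $1\le p<m$ and $0<s<\min\{\frac2p,\frac2{m-1}\}$.*

For $p\ge2$, $p>m-1$, this regularity can also be derived from the classical estimate $\nabla u^{p/2}\in L^2_{\rm loc}$. That estimate fails for signed solutions when $p\le m$.

**Theorem 3 (sharpness).** *Let $m>1$, $d\ge1$ and $1\le p<\infty$. In each of the following cases there is a bounded, compactly supported $u_0$ with $u\notin L^p(0,T;W^{s,p}(B_1))$:*

1. *$s=\frac1m+\frac1p$;*
2. *$s>\min\{\frac2p,\frac2{m-1}\}$. Here $u_0$ can be taken nonnegative.*

The optimal exponent for $p<m$ thus remains undetermined only for signed solutions with $d\ge2$ and $p<p_0$. In that case $p_0$ comes from a compactness argument and is not explicit. The absence of forcing is essential: with a bounded source term, $2/m$ cannot be improved for any $p$ (Section 7).

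**Method.** We do not use velocity averaging. We estimate a regularity scale, in the spirit of [CN], by covering the zero set with DiBenedetto's intrinsic cylinders. Cylinders on which $u^{[m]}$ is almost linear are handled by improvement of flatness, which produces the exponent $1/m+1/p$. The remaining zeros form a null set for a scale-invariant content, by a covering argument reminiscent of [CKN]. Compactness turns this qualitative fact into a contraction, and the contraction survives a small change of exponents.

## 2. Local solutions

In Sections 2–5 we allow $1\le m\le M$, with $M$ fixed. We write $z=(x,t)$, $x=(x_1,x')$ and $v=u^{[m]}$. A *local solution* in an open set $\Omega$ is a continuous $u$ with $\nabla v\in L^2_{\rm loc}$ and $u_t=\Delta v$ in distributions. Put
$$Q^\lambda_r(z_0)=B_r(x_0)\times(t_0-\lambda^{1-m}r^2,\ t_0+\lambda^{1-m}r^2),\qquad Q_r=Q_r^1(0).$$
The *rescaling* of $u$ associated with $Q_r^\lambda(z_0)$ is the local solution
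$$\tilde u(x,t)=\lambda^{-1}u(x_0+rx,\ t_0+\lambda^{1-m}r^2t).$$
Let $\mathcal S$ be the set of local solutions in $Q_2$ with $|u|\le1$. We use two classical facts.

**(F1)** *Local solutions are smooth where $u\neq0$. All derivatives obey uniform interior bounds where $|u|$ is bounded above and away from zero* [LSU].

**(F2)** *A uniformly bounded family of local solutions with $m\in[1,M]$ is locally equicontinuous* [CE, DB, Sa].

We recall why (F2) is uniform in $m$. Normalize $|v|\le1$. Suppose that $\operatorname{osc}v\ge\omega$ in a backward unit cylinder and, after a change of sign, that $\mu=\sup v\ge\omega/2$. For $w=(h-v)_+$ with $|h|\le1$, the energy inequality gives
$$\sup_t\int(\psi w)^2+\iint|\nabla(\psi w)|^2\le C(M)\iint_{\{w>0\}}\big(|\nabla\psi|^2+|\psi\psi_t|\big).$$
By De Giorgi's iteration, if $|\{v<\mu-\omega/4\}|\le\nu(\omega,d,M)$, then $v\ge\mu-\omega/2$ in the half cylinder. Otherwise, apply the weak Harnack inequality to $\mu^{1/m}-\max\{u,(\mu-\omega/4)^{1/m}\}$. This is a supersolution of a divergence-form equation whose ellipticity depends only on $\omega$ and $M$. In both cases the oscillation drops by a definite amount on a cylinder of definite size, and one iterates.

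Below, $H^1$ refers to space and time together.

**Lemma 4.** *Let $u$ be a local solution in $Q_1$ with $|v|\le3$, and let $r<1$. Then $\|v\|_{H^1(Q_r)}\le C$. If $\ell=\ell(x)$ is affine with $\frac12\le|\nabla\ell|\le2$, then*
$$\|v-\ell\|_{H^1(Q_r)}\le C\|v-\ell\|_{L^2(Q_1)}.$$
*Here $C=C(r,d,M)$.*

*Proof.* Rotate so that $\ell$ depends only on $x_1$. Put $w=v-\ell$ and $\zeta=u-\ell^{[1/m]}$. Then $\zeta_t=\Delta w$, and elementary algebra gives
$$\zeta w\ge0,\qquad|\zeta|\le2|\ell|^{1/m-1}|w|.\tag{2.1}$$
Let $D_h$ be the time difference quotient and $w_h$ the Steklov average, so that $\partial_tw_h=D_hw$. Test $D_h\zeta=\Delta w_h$ with $\psi^2D_hw$, where $\psi$ is a cutoff:
$$\iint\psi^2D_h\zeta\,D_hw=\iint\psi\psi_t|\nabla w_h|^2-2\iint\psi D_hw\,\nabla\psi\cdot\nabla w_h.$$
Since $D_h\zeta\,D_hw\ge c(D_hw)^2$, the local $L^2$ norm of $w_t$ is controlled by that of $\nabla w$.

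Next test with $\chi(t)^2\phi(x)^2w$. We have $\zeta w_t=\partial_tB$, where $B=\int_\ell^v(y^{[1/m]}-\ell^{[1/m]})\,dy\in[0,\zeta w]$. Hence
$$\iint\chi^2|\nabla(\phi w)|^2\le\iint\chi^2w^2|\nabla\phi|^2+2\iint|\chi\chi'|\phi^2\zeta w.\tag{2.2}$$
The weight $|\ell|^{1/m-1}$ is integrable in $x_1$, so at each time
$$\int\phi^2\zeta w\,dx\le C\int\sup_{x_1}(\phi w)^2\,dx'\le C\|\phi w\|_{L^2_x}\|\partial_1(\phi w)\|_{L^2_x}.$$
Young's inequality now absorbs the gradient term in (2.2), which proves the second claim. For the first, take $\ell=0$; the right side of (2.2) is then bounded. ∎

Consequently, a bounded sequence of local solutions with exponents $m_n\to m$ has a subsequence converging locally uniformly to a local solution $u$, and smoothly on compact subsets of $\{u\ne0\}$. In particular, the set of pairs $(m,u)$ with $m\in[1,M]$ and $u\in\mathcal S$ is compact.

The next lemma localizes results of Bénilan–Crandall [BC1] and Bénilan–Gariepy [BG].

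**Lemma 5.** *If $u\in\mathcal S$, then*
$$\lim_{K\to\infty}K\,\big|\{z\in Q_{3/2}:\ u\neq0,\ |D_x^2v|>K\}\big|=0.\tag{2.3}$$
*If $d=1$, then $v_x$ is bounded in $Q_{3/2}$.*

*Proof.* For $m=1$ the solution is smooth, so let $m>1$. Any two local solutions satisfy Kato's inequality
$$\partial_t|u-\hat u|\le\Delta|v-\hat v|.$$
This follows by doubling the time variable [O]. Test the equations for $u(x,t)$ and $\hat u(x,t')$ with $\pm\psi H(v(x,t)-\hat v(x,t'))$, where $\psi\ge0$ and $H$ is a smooth increasing approximation of the sign. Add them and drop the term $\psi H'|\nabla(v-\hat v)|^2$. Then let $H\to\operatorname{sgn}$ and concentrate $\psi$ on $t=t'$.

Apply this to the solution $\hat u(x,t)=\gamma u(x,-3+\gamma^{m-1}(t+3))$, with $\gamma$ near $1$. For $0\le\phi\in C_c^\infty(B_2)$ and $|t|<3$, using $v_t\in L^2_{\rm loc}$,
$$\int\phi|\hat u-u|(t)\,dx\le C|\gamma-1|+\int_{-3}^3\!\int|\hat v-v||\Delta\phi|\le C|\gamma-1|.$$
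Fatou's lemma gives
$$\int_{\{u(t)\ne0\}}\phi\,|u+(m-1)(t+3)u_t|\,dx\le C.$$
Thus $1_{\{u\neq0\}}u_t\in L^\infty_tL^1_x(Q_{5/3})$. This function is the distributional time derivative of $u$, as one sees by differentiating $(|u|-\varepsilon)_+\operatorname{sgn}u$ and letting $\varepsilon\to0$. So $\Delta v\in L^\infty_tL^1_x(Q_{5/3})$, which gives the claim for $d=1$.

Take $\phi\in C_c^\infty(B_{5/3})$ equal to $1$ on $B_{3/2}$. Then $g=\Delta(\phi v)\in L^1(Q_{5/3})$. On $Q_{3/2}\cap\{u\neq0\}$ we have $D^2v=\mathcal Tg$ a.e., where $\mathcal T=D^2\Delta^{-1}$ is the Calderón–Zygmund operator in $x$. Split $g=g_1+g_2$ with $\|g_1\|_{L^1}\le\eta$ and $g_2\in L^2$. The weak $(1,1)$ and $L^2$ bounds give
$$K|\{|\mathcal Tg|>K\}|\le C\eta+C\|g_2\|_{L^2}^2/K.$$
Let $K\to\infty$ and then $\eta\to0$. ∎

**The regularity scale.** If $u(z)\neq0$, let $\rho(z)$ be the supremum of all $r$ such that $Q_r^{|u(z)|}(z)\subset\Omega$ and $|u-u(z)|\le|u(z)|/2$ on this cylinder. For $p,\sigma>0$ define
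$$J(u;E)=\iint_{E\cap\{u\ne0\}}|u|^p\rho^{-\sigma},\qquad W(Q_r^\lambda)=\frac{|Q_r^\lambda|}{|Q_1|}\,\lambda^pr^{-\sigma}.$$
We call $W$ the *weight* of the cylinder. We need three properties.

- **(R1)** $|D^2_xu|\le C|u(z)|\rho(z)^{-2}$ on $B_{\rho(z)/2}(x)\times\{t\}$. This is (F1) after rescaling.
- **(R2)** For bounded families, on compact subsets of $\Omega$, a lower bound on $|u(z)|$ gives a uniform lower bound on $\rho(z)$. This follows from (F2).
- **(R3)** Rescaling divides $\rho$ by $r$, and shrinking $\Omega$ can only decrease $\rho$. Hence, if $Q^\lambda_{2r}(z_0)\subset\Omega$ and $\tilde u$ is restricted to $Q_2$, then $J(u;Q^\lambda_r(z_0))\le W(Q_r^\lambda)\,J(\tilde u;Q_1)$. The same holds for corresponding subsets.

## 3. Flat cylinders

**Proposition 6.** *There is $\varepsilon_0=\varepsilon_0(d,M)\in(0,\frac1{16})$ with the following property. If $u$ is a local solution in $Q_2$ with $|v-e\cdot x|\le\varepsilon_0$ for a unit vector $e$, and $\sigma<1+p/m$, then $J(u;Q_1)\le C(d,M,m,p,\sigma)$.*

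*Proof.* **Step 1: the linearized equation.** Let $b=\frac1m|ax_1|^{1/m-1}$ with $\frac12\le a\le2$. Let $w\in H^1_{\rm loc}(Q_1)$ solve $\partial_t(bw)=\Delta w$, with $\|w\|_{L^2(Q_1)}\le1$.

The proof of Lemma 4 applies with $\zeta=bw$, because $c\le b\le C|x_1|^{1/m-1}$. The equation commutes with mollification and differentiation in $(x',t)$. By induction, every derivative $\partial^\alpha w$ in these variables is bounded in $H^1(Q_{1/2})$. Sobolev embedding in $(x',t)$, with values in $H^1(dx_1)\subset L^\infty$, shows that each $\partial^\alpha w$ is bounded in $Q_{1/3}$.

The equation now gives $|\partial_1^2\partial^\alpha w|\le C|x_1|^{1/m-1}$. So each $\partial_1\partial^\alpha w$ is bounded in $Q_{1/4}$, and $\nabla w$ is $\frac1m$-Hölder in $x$ there. Thus $L(x)=w(0)+\nabla w(0)\cdot x$ satisfies
$$|\nabla L|\le C_0,\qquad|w-L|\le C_0\big(|x|^{1+1/m}+|t|\big)\quad\text{in }Q_{1/4},\tag{3.1}$$
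with $C_0=C_0(d,M)$. Fix $\kappa\le\frac1{16}$ with $2C_0|Q_1|^{1/2}\kappa^{1/M}\le\frac14$.

**Step 2: improvement of flatness.** Write $v_{z_0,r}(x,t)=r^{-1}v(x_0+rx,t_0+r^{1+1/m}t)$. This is the rescaling with $\lambda=r^{1/m}$. We claim that there is $\varepsilon_1(d,M)>0$ with the following property. Suppose that
$$|v|\le3\text{ in }Q_1,\qquad v(0)=0,\qquad \tfrac12\le|\nabla\ell|\le2,\qquad E:=\|v-\ell\|_{L^2(Q_1)}\le\varepsilon_1.$$
Then there is an affine $\ell'$ with
$$|v_{0,\kappa}|\le3\text{ in }Q_1,\qquad\|v_{0,\kappa}-\ell'\|_{L^2(Q_1)}\le E/2,\qquad|\nabla\ell'-\nabla\ell|\le C_0E.\tag{3.2}$$

Suppose this fails along a sequence $(m_n,v_n,\ell_n)$ with $0<E_n\to0$. By (F2), $v_n-\ell_n\to0$ locally uniformly, so $\ell_n(0)\to0$. After rotating and passing to a subsequence, $\ell_n$ depends only on $x_1$, $\ell_n\to ax_1$ and $m_n\to m$. The first assertion of (3.2) therefore holds for large $n$.

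By Lemma 4, $w_n=(v_n-\ell_n)/E_n$ is bounded in $H^1_{\rm loc}$, so we may assume $w_n\to w$ in $L^2_{\rm loc}$. The functions $\zeta_n=(u_n-\ell_n^{[1/m_n]})/E_n$ satisfy $\partial_t\zeta_n=\Delta w_n$. By the mean value theorem, they converge to $bw$ in $L^2_{\rm loc}(\{x_1\neq0\})$. For any cutoff $\psi$, (2.1) gives
$$\iint_{\{|x_1|<\eta\}}|\psi\zeta_n|\le C\eta^{1/M}\iint\sup_{x_1}|\psi w_n|\,dx'dt\le C\eta^{1/M}.$$
Hence $\zeta_n\to bw$ in $L^1_{\rm loc}(Q_1)$, and $w$ is as in Step 1. By (3.1) and the choice of $\kappa$, the function $\ell_n'(x)=\kappa^{-1}(\ell_n+E_nL)(\kappa x)$ satisfies (3.2) for large $n$. This is a contradiction.

**Step 3: conclusion.** Assume $e=e_1$ and let $z_0\in Q_{3/2}$ be a zero of $v$. Then $|v_{z_0,1/2}-x_1|\le4\varepsilon_0$ in $Q_1$. For small $\varepsilon_0$ we can iterate Step 2 indefinitely, since the changes of slope form a geometric series. With $r_j=\kappa^j/2$ we obtain affine functions $\ell_j$ such that
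$$|v_{z_0,r_j}|\le3\text{ in }Q_1,\qquad\|v_{z_0,r_j}-\ell_j\|_{L^2(Q_1)}+|\nabla\ell_j-e_1|\le C\varepsilon_0.$$
Since $v_{z_0,r_j}(0)=0$, (F2) shows that for small $\varepsilon_0$ we have $|v_{z_0,r_j}-x_1|\le\kappa/4$ on $\overline{Q}_{1/2}$ for all $j$.

Fix $(x',t)$ with $|x'|,|t|<1$. There is a zero $z_0=(g,x',t)$ with $|g|\le\varepsilon_0$. Let $z=(x_1,x',t)\in Q_1$ and $\delta=|x_1-g|>0$. If $\delta\le\frac14$, choose $j$ with $\kappa/2<\delta/r_j\le\frac12$. At the point corresponding to $z$ we have $\kappa/4\le|v_{z_0,r_j}|\le3$. So by (R2),
$$|v(z)|\le C\delta,\qquad\rho(z)\ge c\delta.$$
If $\delta>\frac14$, then $|v(z)|\ge\frac18$ and the same bounds follow directly from (R2). Thus $|u|^p\rho^{-\sigma}\le C|x_1-g|^{p/m-\sigma}$, which is integrable in $x_1$. ∎

## 4. The singular set has zero content

For $m>1$ we use two closed subclasses of $\mathcal S$.

- $\mathcal S_+$ consists of those $u\geq0$ for which $e^{t/(m-1)}u$ is nondecreasing in $t$.
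- For $d=1$, $\mathcal S_a$ consists of the locally uniform limits of smooth solutions of $\partial_tu^n=\partial_x^2\Phi_{\varepsilon_n}(u^n)$, where $\varepsilon_n\downarrow0$ and $\Phi_\varepsilon(y)=m\int_0^y(\xi^2+\varepsilon^2)^{(m-1)/2}d\xi$.

Fix $u\in\mathcal S$. A cylinder $Q_r^\lambda(z)$ with $\overline{Q^\lambda_{2r}(z)}\subset Q_2$ is called

- *admissible* if $\lambda\le1$ and $|\tilde u|<1$ on $\overline Q_2$;
- *flat* if $|\tilde v-e\cdot x|<\varepsilon_0$ on $\overline Q_2$ for some unit vector $e$.

Rescaling to an admissible cylinder preserves each of $\mathcal S$, $\mathcal S_+$ and $\mathcal S_a$. For $\mathcal S_+$ this uses $\lambda^{1-m}r^2\le1$. Nonnegative solutions have no flat cylinders.

Let $\Sigma$ be the set of zeros of $u$ in $\overline Q_1$ that lie in no flat cylinder. Let $\mathcal H(E)$ be the infimum of $\sum_iW(P_i)$ over countable covers of $E$ by admissible cylinders $P_i$. The content $\mathcal H$ is countably subadditive.

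**Proposition 7.** *$\mathcal H(\Sigma)=0$ in each of the following cases:*

- *(a) $u\in\mathcal S$ and $(p,\sigma)=(m,2)$;*
- *(b) $u\in\mathcal S_+$, $m-1<p\le m$ and $\sigma=2$;*
- *(c) $d=1$, $u\in\mathcal S_a$, $p\ge p_*$ and $0<\sigma<1+p/m$.*

*Proof.* Put $q=2p/\sigma$ and $\theta=q-m+1$. In all cases $\theta>0$. In (c) this follows from $\frac1m+\frac1{p_*}=\frac2{m-1}$. Fix $A\ge2$ with $A^\theta\ge8$. For $j\ge1$ and $K\in2^{\mathbb Z}$ set
$$\lambda_j=A^{-j},\qquad r_{j,K}=(\lambda_j^q/K)^{1/2},\qquad P_{j,K}(z)=Q^{\lambda_j}_{r_{j,K}}(z).$$
This cylinder has time half-length $\lambda_j^\theta/K$, and $\lambda_j^pr_{j,K}^{-\sigma}=K^{\sigma/2}$. Define
$$G_{j,K}=\{z\in\Sigma:\ P_{j,K}(z)\subset Q_{3/2}\text{ and }|u|\le\lambda_j\text{ on }P_{j,K}(z)\},$$
$$\Sigma_{j,K}=G_{j,K}\setminus G_{j+1,K/2}.$$
All constants below are independent of $j$ and $K$.

**Step 1: covering.** Let $D_{j,K}=Q^{2\lambda_j}_{r_{j,K}/4}(0)$. For $z\in G_{j,K}$ the cylinder $z+D_{j,K}$ is admissible. Its volume is comparable to $|P_{j,K}|$, and its weight to $K^{\sigma/2}|P_{j,K}|$. For fixed $K$, the sets $D_{j,K}$ are convex, symmetric and decreasing in $j$.

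Successively for $j=1,2,\dots$, select a maximal family of sets $z+\frac12D_{j,K}$, $z\in G_{j,K}$, disjoint from each other and from those already selected. The corresponding cylinders $z+D_{j,K}$ cover $\bigcup_jG_{j,K}$. Hence
$$\mathcal H\Big(\bigcup_jG_{j,K}\Big)\le CK^{\sigma/2}.\tag{4.1}$$
If we make the same selection for a single $j$ and $z\in\Sigma_{j,K}$, the corresponding cylinders $P_{j,K}(z)$ have bounded overlap. Therefore, if a set $U$ fills a fixed fraction of $P_{j,K}(z)$ for every $z\in\Sigma_{j,K}$, then
$$\mathcal H(\Sigma_{j,K})\le CK^{\sigma/2}|U|.\tag{4.2}$$

**Step 2: nondegeneracy.** Let $\mathcal D$ denote $D_x^2$ in case (a), $\Delta$ in case (b) and $\partial_x$ in case (c). For $z\in\Sigma_{j,K}$, let $\tilde u$ be the rescaling associated with $P_{j,K}(z)$. We claim that, for some $c>0$, there is always a cylinder $z'+Q_{2c}\subset Q_1$ on which
$$|\tilde u|>c,\qquad|\mathcal D\tilde v|>3c.\tag{4.3}$$

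We have $|\tilde u|\le1$ in $Q_1$ and $\tilde u(0)=0$. By the choice of $A$, the cylinder $P_{j+1,K/2}(z)$ is mapped into $Q_{1/2}$, so $\sup_{Q_{1/2}}|\tilde u|\ge1/A$.

If the claim fails, a sequence of such rescalings converges to a local solution $\bar u\not\equiv0$ in $Q_1$, with $\bar u(0)=0$ and $\mathcal D\bar v=0$ on $\{\bar u\ne0\}$. Then $\bar u_t=0$ on $\{\bar u\neq0\}$. By continuity $\bar u$ is independent of $t$, so $\bar v$ is harmonic in $B_1$.

In case (b) this contradicts the strong minimum principle. In case (c) it forces $\bar v\equiv0$. In case (a), analyticity gives $\bar v=a\cdot x$ with $a\neq0$. For small fixed $r$ and $\lambda^m=|a|r$, the cylinder $Q_r^\lambda(0)$ is then flat for all late members of the sequence. Scaling back contradicts the definition of $\Sigma$. The claim follows.

In particular, (4.2) applies to $U_j=Q_{3/2}\cap\{c\lambda_j<|u|\le\lambda_j\}$. These sets have bounded overlap as $j$ varies.

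**Step 3: reduction.** The set $N_0=\bigcap_K\bigcup_jG_{j,K}$ is $\mathcal H$-null, by (4.1) with $K\to0$. The set $N_1=\bigcup_K\limsup_j\Sigma_{j,K}$ is $\mathcal H$-null by (4.2), because $\sum_j|U_j|<\infty$.

For large $K$, uniform continuity gives $\Sigma=G_{1,K}$. Fix such a $K$ and let $z\in\Sigma\setminus(N_1\cup\bigcup_j\Sigma_{j,K})$. Since $G_{j+1,K/2}\subset G_{j+1,K}$, induction gives $z\in G_{j,K}$ for all $j$. Since $z\notin N_1$, if $z\in G_{j,K'}$ for all large $j$, the same holds with $K'/2$ in place of $K'$. Thus $z\in N_0$. It therefore suffices to prove
$$\lim_{K\to\infty}\sum_j\mathcal H(\Sigma_{j,K})=0.\tag{4.4}$$

**Step 4: cases (a) and (b).** On $Q_{3/2}\cap\{u\ne0\}$, put $F=|D^2v|$ in case (a) and $F=u^{\theta-1}|u_t|$ in case (b). We have $\theta=1$ in (a), $\theta\le1$ in (b), and $\lambda_j^{\theta-1+m}r_{j,K}^{-2}=K$. Hence (4.3) allows us to take $U=U_j\cap\{F>cK\}$ in (4.2). Summing over $j$,
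$$\sum_j\mathcal H(\Sigma_{j,K})\le CK|\{F>cK\}|.$$
In case (a) this tends to zero by (2.3). In case (b), $(e^{t/(m-1)}u)^\theta$ is bounded and nondecreasing in $t$. So $F\in L^1$, and (4.4) follows again.

**Step 5: case (c).** We combine a Sturm-type count with a growth estimate for thin domains in the style of Landis.

Let $K\ge1$ and $\Sigma_{j,K}\neq\emptyset$. With $c$ from (4.3), write
$$\lambda=\lambda_j,\quad r=r_{j,K},\quad\tau=\lambda^{1-m}r^2,\quad b=c\lambda^m/r,\quad l=b^{\frac{m-1}{m+1}},\quad3\beta=1+\frac pm-\sigma.$$
By (4.3) and Lemma 5, $b\le C$.

Let $U$ be the union of the cylinders $z'+Q_c$ from Step 2, scaled back. Split $U=U^+\cup U^-$ according to the sign of $v_x$. For $(x,t)\in U^+$ we have
$$c\lambda<|u|\le\lambda\ \text{ and }\ v_x>3b\quad\text{on }[x-cr,x+cr]\times[t-c^2\tau,t]\subset Q_{3/2}.\tag{4.5}$$
We claim that, for small $r$,
$$\text{every time slice of }U^\pm\text{ has length at most }Cr^{1-2\beta}/l.\tag{4.6}$$
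Granting this, (4.2) gives
$$\mathcal H(\Sigma_{j,K})\le C\lambda^pr^{1-\sigma-2\beta}/l\le Cb^{(p-p_*)/m}r^{\beta}\le Cr_{j,K}^\beta.$$
The sum over $j$ is $O(K^{-\beta/2})$, which proves (4.4).

It remains to prove (4.6). By symmetry, consider the slice of $U^+$ at a time $t_0$. Let $u^n$ be as in the definition of $\mathcal S_a$, and put $V=\Phi_{\varepsilon_n}(u^n)$ and $w=V_x$. The convergence is smooth on compact subsets of $\{u\neq0\}$. We may thus fix $n$ so large that $|V|\le2\lambda^m$ and $w>2b$ on all the rectangles (4.5). On $\mathcal R=[-\frac74,\frac74]\times[-3,t_0]$ we have
$$w_t=(\alpha w_x)_x,\qquad|V|^{1-1/m}\le\alpha:=\Phi_{\varepsilon_n}'(u^n)\le C,\qquad\iint_{\mathcal R}w^2\le C.$$
The last bound is the usual energy estimate.

Let $D$ be a component of $\mathcal R\cap\{w>b\}$ that meets the slice of $U^+$ at $t_0$.

*The component $D$ is not too small.* The function $f=(w-b)1_D$ is Lipschitz. Let $0\le\phi\le1$ be a cutoff vanishing near the parabolic boundary of $\mathcal R$. Testing with $f\phi^2$ gives
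$$\sup_t\int(f\phi)^2+\iint\alpha\,(f\phi)_x^2\le C\iint f^2(|\phi_t|+\phi_x^2).\tag{4.7}$$
Let $I$ be a component of a time slice $D_t$. Since $V_x>b$ on $I$, we have $\int_I\alpha^{-1}\le Cb^{1/m-1}|I|^{1/m}$. As $f\phi$ vanishes at the ends of $I$, Cauchy–Schwarz yields
$$\int_I(f\phi)^2\le C(|I|/l)^{1+1/m}\int_I\alpha\,(f\phi)_x^2.\tag{4.8}$$

Suppose $|D|\le r^{2\beta}l$. The times with $|D_t|>r^\beta l$ have measure at most $r^\beta$. Use the first term of (4.7) at those times and (4.8) at the others. This gives
$$\iint(f\phi)^2\le Cr^\beta\iint f^2(|\phi_t|+\phi_x^2).$$
Iterating with $k$ nested cutoffs gives $\iint_{\mathcal R\cap Q_{3/2}}f^2\le C_kr^{k\beta}$.

On the other hand, $D$ contains a rectangle (4.5), on which $f\ge b$. Since $\lambda^q\ge r^2$ and $\tau\ge r^2$, the same integral is at least $c^3b^2r\tau\ge c^5r^{3+4m/q}$. For $k\beta>3+4m/q$ and small $r$, this is a contradiction. Hence $|D|>r^{2\beta}l$, and there are at most $Cr^{-2\beta}/l$ such components.

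*The slice $D_{t_0}$ is an interval.* Otherwise there are $y_1<y<y_2$ with $y_1,y_2\in D_{t_0}$ and $w(y,t_0)\le b$. Join $(y_1,t_0)$ to $(y_2,t_0)$ by a path in $D$. On this path $w>b'$ for some $b'>b$. By the minimum principle, the component of $\mathcal R\cap\{w<b'\}$ containing $(y,t_0)$ reaches the parabolic boundary of $\mathcal R$. It must then cross the path, which is impossible.

On the interval $D_{t_0}$ we have $V_x>b$. So its subset where $|V|\le2\lambda^m$ has length at most $4\lambda^m/b=4r/c$. Summing over the components proves (4.6). ∎

## 5. The local estimate

**Proposition 8.** *There is $\delta=\delta(d,M)\in(0,1)$ such that $\sup_{u\in\mathcal S}J(u;Q_1)<\infty$ whenever*
$$1\le m\le M,\qquad|p-m|\le\delta,\qquad|\sigma-2|\le\delta,\qquad\sigma<1+p/m.$$
*The supremum over $\mathcal S_+$ is finite for the exponents in Proposition 7(b), and the supremum over $\mathcal S_a$ is finite for those in Proposition 7(c).*

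*Proof.* Let $m^*\in[1,M]$, and let $u^*\in\mathcal S$ be a solution with exponent $m^*$. Its zero set in $\overline Q_1$ is compact. By Proposition 7(a), there are finitely many cylinders and a constant $c>0$ such that:

1. each cylinder is designated flat or admissible, and has that property;
2. the admissible ones have total weight less than $\frac12$ for $(p,\sigma)=(m^*,2)$;
3. $|u^*|>c$ on the part of $\overline Q_1$ that they do not cover.

These are finitely many open conditions. With the same parameters $(z_i,\lambda_i,r_i)$, they persist for $(m,u)$ near $(m^*,u^*)$ and $(p,\sigma)$ near $(m,2)$. The set of pairs $(m,u)$ is compact. Hence there is $\delta>0$ such that finitely many of these families serve all $(m,u)$ and all $(p,\sigma)$ with $|p-m|,|\sigma-2|\le\delta$.

Now fix $m,p,\sigma$ as in the statement. For $\mu>0$ put
$$X(\mu)=\sup_{u\in\mathcal S}J\big(u;Q_1\cap\{|u|>\mu\}\big).$$
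This is finite by (R2). The uncovered part of $Q_1$ contributes at most $C$, by (R2). The flat cylinders contribute at most $C$, by Proposition 6 and (R3). On an admissible cylinder $P_i$ we have $\tilde u\in\mathcal S$, and $|u|>\mu$ implies $|\tilde u|>\mu$ because $\lambda_i\le1$. So $P_i$ contributes at most $W(P_i)X(\mu)$. Therefore
$$X(\mu)\le C+\tfrac12X(\mu),$$
with $C$ independent of $\mu$. Let $\mu\to0$.

For $\mathcal S_+$ and $\mathcal S_a$ the argument is the same, with $m,p,\sigma$ held fixed. For $\mathcal S_+$ there are no flat cylinders, so the condition $\sigma<1+p/m$ is not needed. ∎

## 6. Proof of Theorems 1 and 2

Let $u$ solve (1.1), and put $k=d(m-1)+2$. We use the following standard facts; see [V].

- $u$ is a local solution for $t>0$, with $\|u(t)\|_1\le\|u_0\|_1$ and $\|u(t)\|_\infty\le Ct^{-d/k}\|u_0\|_1^{2/k}$.
- Let $N=\sup_{R\ge1}R^{-d-2/(m-1)}\int_{B_R}|u_0|$. Then $\|u(t)\|_{L^\infty(B_2)}\le Ct^{-d/k}N^{2/k}$ for $0<t\le cN^{1-m}$ [BCP].
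- If $u_0\ge0$, then $u_t\ge-u/((m-1)t)$ [BC1].
- If $d=1$, then after any positive time $u$ is a locally uniform limit of smooth solutions of $\partial_tu^n=\partial_x^2\Phi_{\varepsilon_n}(u^n)$. Here one restarts from uniformly bounded smooth approximations of the data. Convergence in $L^1$ is proved in [BC2], and equicontinuity holds as in (F2).

Let $\mathcal M$ be the centred maximal function. By the second fact and scaling, there is $\varepsilon_*>0$ such that, for all $\lambda,\tau>0$ and $r=(\tau\lambda^{m-1})^{1/2}$,
$$\mathcal Mu_0(x)\le\varepsilon_*\lambda\quad\Longrightarrow\quad|u|\le\lambda\ \text{ on }B_{2r}(x)\times(\tau,9\tau)=Q_{2r}^\lambda((x,5\tau)).$$
The corresponding rescaling lies in $\mathcal S$. It lies in $\mathcal S_+$ if $u_0\ge0$, and in $\mathcal S_a$ if $d=1$.

Suppose that Proposition 8 holds for the relevant class with exponents satisfying
$$1\le p<m,\qquad2p/m\le\sigma<2.\tag{6.1}$$
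Define $\rho$ relative to $\Omega=\mathbb R^d\times(0,\infty)$. Whenever $\mathcal Mu_0(x)\le\varepsilon_*\lambda$, (R3) gives
$$J\big(u;B_r(x)\times(4\tau,6\tau)\big)\le C\tau\lambda^pr^{d-\sigma}.\tag{6.2}$$

**Summation down to $t=0$.** Fix $\tau\le T$. For $j\ge0$ put
$$E_j=\{\mathcal Mu_0\le\varepsilon_*2^j\},\qquad r_j=(\tau2^{j(m-1)})^{1/2},\qquad O_j=\{x:\operatorname{dist}(x,E_j)<r_j/2\},$$
and let $O_{-1}=\emptyset$. The sets $O_j$ increase to $\mathbb R^d$.

Let $Y_j$ be a maximal $r_j/2$-separated subset of $B_R\cap(O_j\setminus O_{j-1})$. The latter set is covered by $\#Y_j$ balls of radius $r_j$ centred in $E_j$. For $j\ge1$, the balls $B_{r_{j-1}/4}(y)$, $y\in Y_j$, are disjoint and miss $E_{j-1}$. The weak $(1,1)$ inequality therefore gives $\#Y_j\,r_j^d\le C2^{-j}\|u_0\|_1$. Also $\#Y_0\,r_0^d\le C(R,T)$. By (6.2),
$$J\big(u;B_R\times(4\tau,6\tau)\big)\le C(1+\|u_0\|_1)\,\tau^{1-\sigma/2}\sum_{j\ge0}2^{j(p-1-(m-1)\sigma/2)}.$$
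By (6.1), the exponent in the series is at most $p/m-1<0$. Summing over $\tau=T(4/5)^n$, $n\geq0$, and using $\sigma<2$, we obtain
$$J\big(u;B_R\times(0,T)\big)\le C(1+\|u_0\|_1).\tag{6.3}$$

**From $\rho$ to Sobolev norms.** Put $s_1=\sigma/p<2$. Let $G=|u|\rho^{-s_1}$ where $u\ne0$, and $G=0$ elsewhere. At each fixed time,
$$|u(x+h)-2u(x)+u(x-h)|\le C|h|^{s_1}\big(G(x-h)+G(x)+G(x+h)\big).\tag{6.4}$$
Indeed, if one of the three points $y$ has $u(y)\ne0$ and $\rho(y)>4|h|$, then (6.4) follows from (R1). Otherwise $|u(y)|\le(4|h|)^{s_1}G(y)$ at all three points.

By (6.3), $G$ is bounded in $L^p(B_R\times(0,T))$ by $C(1+\|u_0\|_1)$. The same bound holds for $u$, by the $L^1$–$L^\infty$ estimate and $d(p-1)<k$. Both bounds persist for every $\tilde p\in[1,p]$.

Raise (6.4) to the power $\tilde p$ and integrate against $|h|^{-d-s\tilde p}\,dh\,dx\,dt$ over $\{x\pm h\in B_R,\ 0<t<T\}$. By the characterization of Besov spaces through second differences [Tr], this bounds $u$ in $L^{\tilde p}(0,T;B^s_{\tilde p,\tilde p}(B_R))$ for all $0<s<s_1$. Hence **(1.2) holds for all $s<\sigma/p$ and all integrability exponents in $[1,p]$.**

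**Choice of exponents.** For Theorem 1, take $M=\max(m,2)$ and $p_0=\max(1,m-\delta/2)$. If $p_0\le p<m$, every $\sigma$ slightly smaller than $1+p/m$ satisfies both Proposition 8 and (6.1). This gives all $s<\frac1m+\frac1p$. The case $p<p_0$ follows from the case $p=p_0$.

If $m\le m_0:=1+\delta(d,2)/2$, then $p_0=1$. If $d=1$, use the class $\mathcal S_a$, which allows every $p\in[\max(1,p_*),m)$.

For Theorem 2, use $\mathcal S_+$. Since $\rho\le2$ for solutions in $Q_2$, Proposition 8 also holds on $\mathcal S_+$ for all $\sigma<2$. Letting $\sigma\uparrow2$ gives all $s<2/p$ when $p>m-1$. For $p\le m-1$, use an integrability exponent slightly larger than $m-1$. ∎

## 7. Proof of Theorem 3

**Part 1.** Let $\varphi=\prod_i\sin\pi x_i$. Let $u_0=\varphi^{[1/m]}$ on $(-1,1)\times(0,1)^{d-1}$, and $u_0=0$ elsewhere. By uniqueness $u$ is odd in $x_1$. By comparison in the half-space, $u\ge0$ for $x_1>0$.

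Let $a'=-d\pi^2a^m$ with $a(0)=1$, so that $a(t)>0$ for all $t\geq 0$. On $(0,1)^d$ the function $\underline u=a(t)\varphi^{1/m}$ satisfies
$$\underline u_t-\Delta\underline u^m=d\pi^2a^m(\varphi-\varphi^{1/m})\le0.$$
Hence $u\ge\underline u$ there. So for all $t>0$ and $x'\in(0,1)^{d-1}$,
$$u(0,x',t)=0,\qquad\liminf_{x_1\downarrow0}x_1^{-1/m}u(x_1,x',t)>0.\tag{7.1}$$

Let $s=\frac1m+\frac1p$. The space $W^{s,p}(\mathbb R)$ embeds in $C^{1/m}$, and smooth functions are dense in it. Its elements therefore satisfy $f(x_1)-f(0)=o(|x_1|^{1/m})$. A function in $W^{s,p}(B_1)$ is locally in $W^{s,p}$ on almost every line parallel to $e_1$. Thus (7.1) shows that $u(t)\notin W^{s,p}(B_1)$ for every $t>0$.

**Part 2.** We may assume that $s$ is not an integer. Choose disjoint balls $B_{4r_j}(x_j)\subset B_1$ with $r_j^d=c/(j\log^2(j+1))$. This is possible for small $c$ because the volumes are summable. Note that $\sum_jr_j^{d-\varepsilon}=\infty$ for every $\varepsilon>0$. Put
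$$u_0=\sum_j\lambda_j1_{B_{r_j}(x_j)},\qquad\tau_j=\lambda_j^{1-m}r_j^2,$$
where either $\lambda_j=1$ for all $j$, or $\lambda_j=r_j^{2/(m-1)}$ for all $j$.

Let $2r_j<|y-x_j|<3r_j$. In both cases $u_0(x)\le(|x-y|^2/\tau_j)^{1/(m-1)}$. Comparison with the exact solution
$$\left(\frac{|x-y|^2}{\tau_j-\frac{2mk}{m-1}t}\right)^{1/(m-1)}$$
shows that $u(t)$ vanishes on this annulus for $t\le c\tau_j$.

Next compare from below with the solution whose datum is $\lambda_j1_{B_{r_j}(x_j)}$. By scaling and continuity in $L^1$, the mean of $u(t)$ over $B_{r_j}(x_j)$ is at least $\lambda_j/2$ for $t\le c\tau_j$.

By equivalence of norms on polynomials, the distance in $L^p(B_{3r_j}(x_j))$ from $u(t)$ to the polynomials of degree less than $s$ is therefore at least $c\lambda_jr_j^{d/p}$. The fractional Poincaré inequality, summed over the disjoint balls, gives
$$\int_0^T\|u(t)\|_{W^{s,p}(B_1)}^p\,dt\ge c\sum_j\tau_j\lambda_j^pr_j^{d-sp}.$$
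For the first choice of $\lambda_j$, the sum diverges when $s>2/p$. For the second, it diverges when $s>2/(m-1)$. ∎

**Remark (forcing).** Take the same balls and $0\le\phi\in C_c^\infty(B_1)$, $\phi\not\equiv0$. Put $v=\sum_jr_j^2\phi((x-x_j)/r_j)$. Then $u=v^{1/m}$ is a stationary solution of $u_t=\Delta u^m+S$, where $S=-\Delta v$ is bounded and compactly supported. The argument of Part 2 shows that $u\notin W^{s,p}(B_1)$ for any $s>2/m$ and $p\ge1$.
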